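\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ordC}{\mathrm{ord}_C}
\DeclareMathOperator{\ind}{ind}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\tH}{\tilde{H}}
\newcommand{\sm}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
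\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{Optimal bounds for non-cuspidal torsion of modular Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the torsion of the modular Jacobian $J_0(N)$ for every level $N$ and over every number field. We prove that a torsion point of degree $d$ has order at most $2^{13}d^2$ modulo the cuspidal subgroup, and that every odd prime power $p^a$ dividing this order satisfies $\varphi(p^a)\le d$. The first bound is optimal up to the constant, and the second is attained for every $p^a$. In particular, over a field of degree $d$, the $p$-primary torsion is cuspidal for all $p>d+1$.
\end{abstract}
\maketitle

\section{Introduction}
Let $N$ be a positive integer, let $J=J_0(N)$, and let $C\subset J(\Qb)$ be the finite group generated by the differences of cusps of $X_0(N)$. For prime $N$, Mazur \cite{Maz} proved Ogg's conjecture that every rational torsion point of $J$ lies in $C$.

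For square-free $N$, Ohta \cite{Oht} proved the $p$-primary part of the same statement when $p\ge5$, and when $p=3\nmid N$. Ribet and Wake \cite{RW} found a second proof for $p\nmid 6N$, which compares annihilators in the Hecke algebra. Yoo \cite{Yoo} treated all $N$ for $p\ge 5$ with $p^2\nmid N$. Recently Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} proved the statement for all $N$ and all $p$; they report that Laurent has also announced a proof.

Over larger fields there is torsion outside $C$, as the Shimura subgroup shows. Earlier work on this torsion concerns prime level or abelian fields. For prime $N$, Ribet \cite{Rib99} identified the torsion points unramified at $N$ with the kernel of the Eisenstein ideal. For $M\mid N$ and $p\nmid M\varphi(M)$, the $p$-primary torsion of $J_1(N)$ over $\Q(\zeta_M)$ is cuspidal \cite[Theorem 1.7]{NNWZZ}. See Lupoian \cite{Lup} for intermediate curves of prime level.

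In this article we determine how far Ogg's conjecture can fail over an arbitrary number field of given degree. For a torsion point $x\in J(\Qb)$, let $\ordC(x)$ be the order of $x$ modulo $C$, and call $[\Q(x):\Q]$ the \emph{degree} of $x$.

\begin{thm}\label{thm:total}
For every $N$, every torsion point $x$ of $J_0(N)$ of degree $d$ satisfies
\[
\ordC(x)\le 2^{13}d^2.
\]
\end{thm}

\begin{thm}\label{thm:primary}
Let $x$ be a torsion point of $J_0(N)$ of degree $d$, and let $p^a$ be a prime power dividing $\ordC(x)$. If $p$ is odd, then $\varphi(p^a)\le d$. If $p=2$, then $p^a\le 2^9d$.
\end{thm}

\begin{cor}\label{cor:ogg}
If $K$ is a number field and $p>[K:\Q]+1$, then $J_0(N)(K)[p^\infty]\subseteq C$ for every $N$.
\end{cor}

The main theorem of \cite{RW} is the case of the corollary in which $K=\Q$, the level is square-free and $p\nmid 6N$. Our bounds are optimal, already at square-free level.

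\begin{thm}\label{thm:sharp}\hfill
\begin{enumerate}
\item For every odd prime power $p^a$, there are a prime $N$ and a torsion point $x$ of $J_0(N)$ of degree $\varphi(p^a)$ with $\ordC(x)=p^a$.
\item For infinitely many $d$, there are a square-free $N$ and a torsion point $x$ of $J_0(N)$ of degree $d$ with $\ordC(x)\ge d(d+1)/2$.
\end{enumerate}
\end{thm}

We have not tried to find the best constants in place of $2^{13}$ and $2^9$. Because of them, our results do not recover the $2$-primary part of the theorem of \cite{NNWZZ} over $\Q$.

\subsection{Structure of the proof}
The central case is that of abelian fields.

\begin{thm}\label{thm:abelian}
Let $K$ be an abelian number field whose Galois group has exponent $e$, and let $x\in J(K)[p^\infty]$. Then $2^8pe\,x\in C$. If $\mu_p\not\subset K$, then $ex\in C$.
\end{thm}

In Sections \ref{sec:prelim} and \ref{sec:orbits} we deduce Theorems \ref{thm:total} and \ref{thm:primary} from Theorem \ref{thm:abelian}. The only other input is the Eichler--Shimura relation, used as a Cayley--Hamilton identity in the manner of Boston, Lenstra and Ribet \cite{BLR}. It forces a point of large order modulo $J(\Q^{\mathrm{ab}})$ to have many conjugates.

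The proof of Theorem \ref{thm:abelian} has three steps. In Section \ref{sec:q} we regard a torsion point as a Kummer class and attach to it a $q$-expansion. The idea of controlling such an expansion by the Eichler--Shimura relation and the unbounded denominators theorem \cite{CDT} is that of \cite{NNWZZ}. In Section \ref{sec:siegel} we let the level grow and treat the expansions like a Kirillov model. We show that, up to a factor of $8$, every Kummer class with cyclotomic coefficients comes from Siegel units. In Section \ref{sec:descent} we return to level $\Gamma_0(N)$ by computing invariants in Kubert's universal distribution \cite{Kub}. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $k=\Q^{\mathrm{ab}}$, let $G_K=\Gal(\Qb/K)$, and let $\epsilon:G_\Q\to\hat\Z^\times$ be the cyclotomic character. For a torsion point $x$ of $J$, let $x_p$ be its $p$-primary component and let $V(x)$ be the group generated by its conjugates. We attach to $x$ the following data:
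\begin{itemize}
\item the fields $K=\Q(x)$ and $K_0=K\cap k$, and the degree $d=[K:\Q]$;
\item the exponent $e$ of $\Gal(K_0/\Q)$;
\item the size $b=[k(x):k]=[K:K_0]$ of the $G_k$-orbit of $x$;
\item the order $w_0$ of $x$ modulo $J(k)$.
\end{itemize}
Note that $eb$ divides $d$.

\subsection{The Eichler--Shimura relation}
For $\sigma\in G_\Q$, consider the endomorphism
\[
t(\sigma)=\sigma+\epsilon(\sigma)\sigma^{-1}
\]
of $J(\Qb)_{\mathrm{tor}}$. By the Eichler--Shimura relation and the Chebotarev density theorem, it agrees on each $J[m]$ with a Hecke operator. Hence \emph{$t(\sigma)$ commutes with $G_\Q$}.

\begin{lem}\label{lem:ES}
Let $x\in J[p^\infty]$, let $V=V(x)$, and let $\rho\in G_\Q$.
\begin{enumerate}
\item If $\rho$ commutes with $G_\Q$ on $V$, then $(\epsilon(\rho)-\rho^2)V\subseteq J(k)$.
\item If $\rho x=x$, then $\rho^i-1=(1+\epsilon(\rho)+\dots+\epsilon(\rho)^{i-1})(\rho-1)$ on $V$. In particular, if also $\epsilon(\rho)\equiv1\pmod p$, then $\rho$ has $p$-power order on $V$.
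\item If $\rho x=x$ and $\rho$ has order $m$ on $V$, then there is $\gamma\in G_\Q$ such that the commutators $\gamma^{-1}\rho^i\gamma\rho^{-i}$, for $0\le i<m$, send $x$ to $m$ distinct points.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $\lambda=\epsilon(\rho)-\rho^2$. On $V$ we have $\rho\,t(\rho\sigma)-\rho^2t(\sigma)=\epsilon(\sigma)\lambda\sigma^{-1}$. So $\lambda\sigma$ commutes with $G_\Q$ for every $\sigma$, and $G_\Q$ acts on $\lambda V$ through an abelian group.

(2) The operator $t(\rho)-1-\epsilon(\rho)$ kills $x$, hence $V$. Thus $\rho(\rho-1)=\epsilon(\rho)(\rho-1)$ on $V$.

(3) Choose $\gamma$ such that $(\rho-1)\gamma x$ has maximal order. By (2), a power of $\rho$ that fixes $\gamma x$ is trivial on $V$. So the points $\gamma^{-1}\rho^i\gamma x$ are distinct.
\end{proof}

Call $x\in J[p^\infty]$ \emph{unipotent} if $G_k$ acts on $V(x)$ through a $p$-group.

\begin{lem}\label{lem:decomp}
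Every $x\in J[p^\infty]$ is a sum $x'+x''$ of points of $V(x)$ defined over $\Q(x)$, where $x'$ is unipotent and $w_0x''=0$.
\end{lem}
\begin{proof}
The $t(\sigma)$ generate a finite commutative ring of endomorphisms of $V=V(x)$. Decompose $V=\bigoplus V_{\mathfrak m}$ according to its maximal ideals. Suppose that $V_{\mathfrak m}\cap J(k)\ne0$. For $\sigma\in G_k$, the operator $t(\sigma)-2=\sigma^{-1}(\sigma-1)^2$ then lies in $\mathfrak m$, so $\sigma$ is unipotent on $V_{\mathfrak m}$. Let $x'$ be the sum of the components of $x$ at these $\mathfrak m$. The other components of $w_0x\in J(k)$ are zero.
\end{proof}

\section{Galois orbits and the order modulo $C$}\label{sec:orbits}
In this section we assume Theorem \ref{thm:abelian} and prove Theorems \ref{thm:total} and \ref{thm:primary}.

\subsection{A lower bound for orbits}
The fields $\Q(x_p)$ need not be linearly disjoint. We get around this by treating the primes in decreasing order.

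\begin{prop}\label{prop:orbit}
Let $x$ be a torsion point defined over a number field $L$, and let $\cN$ be a closed normal subgroup of $G_\Q$. The image of $\cN\cap G_L$ in $(\Z/w_0\Z)^\times$ has order at most $2\,|(\cN\cap G_k)x|$. The factor $2$ can be omitted if $w_0$ is odd.
\end{prop}
\begin{proof}
We use induction on the number of primes dividing $w_0$, the case $w_0=1$ being trivial. Let $p$ be the largest of them, and write $w_0=p^aw'$ with $p\nmid w'$. Choose $\rho\in\cN\cap G_L$ whose image in $(\Z/p^a\Z)^\times$ has maximal order $m$. The image of $\cN\cap G_L$ in this group has order $m$ if $p$ is odd, and order at most $2m$ if $p=2$. In the latter case $w'=1$.

If $\rho^i$ is trivial on $V(x_p)$, then $\epsilon(\rho)^i\equiv1\pmod{p^a}$ by Lemma \ref{lem:ES}(1). So $\rho$ has order at least $m$ on $V(x_p)$, and $|(\cN\cap G_k)x_p|\ge m$ by Lemma \ref{lem:ES}(3). Let $\cN'$ be the kernel of the action of $\cN$ on $V(x_p)$. Then
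\[
|(\cN\cap G_k)x|\ge m\,|(\cN'\cap G_k)(x-x_p)|.
\]
Suppose that $\sigma\in\cN\cap G_L$ is trivial in $(\Z/p^a\Z)^\times$. By Lemma \ref{lem:ES}(2), some $\sigma^{p^i}$ lies in $\cN'$. Since $p\nmid\varphi(w')$, the image of $\sigma$ in $(\Z/w'\Z)^\times$ lies in the image of $\cN'\cap G_L$. Now apply the induction hypothesis to $x-x_p$ and $\cN'$.
\end{proof}

Let $w_K$ be the number of roots of unity in $K=\Q(x)$, let $w=\mathrm{lcm}(w_0,w_K)$, and let $\Omega$ be the image of $G_K$ in $(\Z/w\Z)^\times$. Then $\Omega$ injects into $(\Z/w_0\Z)^\times$, and $(\Z/w\Z)^\times/\Omega$ is a quotient of $\Gal(K_0/\Q)$. Taking $\cN=G_\Q$ in the proposition gives
\begin{equation}\label{eq:phi}
\varphi(w)\le 2d,\qquad\text{and}\qquad\varphi(w)\le d\ \text{ if $w_0$ is odd}.
\end{equation}

\subsection{The total order}
\begin{proof}[Proof of Theorem \ref{thm:total}]
Let $\beta$ be the product of the odd primes $p\mid w_K$ such that $p$ divides $[k(x_p):k]$. We first show that
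\begin{equation}\label{eq:div}
\ordC(x)\mid 2^9we\beta.
\end{equation}
Since $w_0x\in J(K_0)$, Theorem \ref{thm:abelian} gives the $p$-part of \eqref{eq:div} unless $p$ is odd, $p\mid w_K$ and $p\nmid\beta$. For such $p$, write $x_p=x'+x''$ as in Lemma \ref{lem:decomp}. The degree $[k(x'):k]$ is a power of $p$ dividing $[k(x_p):k]$, so $x'\in J(K_0)$. Hence $pe\,x'\in C$. As $p\mid w$ and $wx''=0$, this proves \eqref{eq:div}.

Let $r$ be the number of odd primes dividing $w$. By \eqref{eq:phi}, we have $w\le2^{r+1}\varphi(w)\le2^{r+2}d$. It is therefore enough to prove
\begin{equation}\label{eq:gain}
2^re\beta\le4d.
\end{equation}
Let $\cN$ be the kernel of the action of $G_\Q$ on $\bigoplus_{p\mid\beta}V(x_p)$. The size of the $G_k$-orbit of $\sum_{p\mid\beta}x_p$ is divisible by $\beta$, so $|(\cN\cap G_k)x|\le b/\beta$. By Lemma \ref{lem:ES}(2), the index of $\cN\cap G_K$ in $G_K$ is odd. Proposition \ref{prop:orbit} now shows that the $2$-primary part of $\Omega$ has order at most $2b/\beta$.

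An elementary abelian $2$-quotient of $\Gal(K_0/\Q)$ has order at most $2[K_0:\Q]/e$. Since $(\Z/w\Z)^\times$ maps onto $(\Z/2\Z)^r$, we get $2^r\le(2b/\beta)(2[K_0:\Q]/e)$, which is \eqref{eq:gain}.
\end{proof}

\subsection{The primary parts}
\begin{proof}[Proof of Theorem \ref{thm:primary}]
We may assume that $x=x_p$ and $\ordC(x)=p^a$. The point $x''$ of Lemma \ref{lem:decomp} satisfies the required bound by \eqref{eq:phi}, so we may assume that $x$ is unipotent. Put $V=V(x)$. If $k(px)\ne k(x)$, then $[\Q(x):\Q(px)]\ge p$, and the result follows by induction on the order of $x$. So assume that $k(px)=k(x)$. Applying this to the conjugates of $x$, we find:
\begin{equation}\label{eq:faithful}
\text{an element of $G_k$ that is trivial on $pV$ is trivial on $V$.}
\end{equation}

Since $G_KG_k=G_{K_0}$, there is $\rho\in G_K$ whose $p$-adic cyclotomic character is $(1+2p)^e$. Suppose that $\rho$ is nontrivial on $V$. By Lemma \ref{lem:ES}(2), some power of $\rho$ is nontrivial on $V$ and trivial on $pV$. Lemma \ref{lem:ES}(3), applied to this power, contradicts \eqref{eq:faithful}. So $\rho$ is trivial on $V$, and $2peV\subseteq J(k)$ by Lemma \ref{lem:ES}(1).

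Let $y\in J(K_0)$ be the sum of the $G_k$-orbit of $x$, and put $y'=e(bx-y)$. Then $2py'=0$, so $2^8peb\,x\in C$ by Theorem \ref{thm:abelian}. This settles the case $p=2$. For odd $p$ it shows that $p^{a-1}\mid d$, which suffices if $\mu_p\subset K$.

Now let $\mu_p\not\subset K$. Then $ey\in C$, and we will show that $y'\in C$; this gives $p^a\mid d$. If $b=1$, then $y'=0$. Otherwise $p\mid b$, so $y'\in J(K_0)$. Let $\mathcal G$ be the image of $G_\Q$ in $\mathrm{Aut}(V)$. Its commutator subgroup is a $p$-group, so its Sylow $p$-subgroup $\Pi$ is normal. By Theorem \ref{thm:abelian}, it is enough to show that $\Pi$ fixes $y'$. We always lift elements of $\Pi$ to elements of $G_\Q$ with $\epsilon\equiv1\pmod p$.

We claim that $\Pi$ is abelian. If not, there are $\sigma,\gamma\in\Pi$ and a central element $c\ne1$ of $\Pi$ such that $\gamma\sigma\gamma^{-1}=c\sigma$. Conjugating $t(\sigma)$ by $\gamma$ and by $\gamma^{-1}$ and adding, we get $2t(\sigma)=(c+c^{-1})t(\sigma)$. The operator $t(\sigma)$ is invertible, because $t(\sigma)-2$ is nilpotent. Hence $(c-1)^2=0$ and $c^i=1+i(c-1)$. A suitable power of the commutator $c$ then contradicts \eqref{eq:faithful}.

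It follows that $\Pi=\Pi^{\mathcal G}\times[\Pi,\mathcal G]$. The second factor fixes $y'\in J(k)$. For $\rho\in\Pi^{\mathcal G}$, Lemma \ref{lem:ES}(1) shows that $\epsilon(\rho)-\rho^2$ kills $(\sigma-1)V$ for all $\sigma\in G_k$. So it kills $y'$. Since $py'=0$, we obtain $\rho^2y'=y'$, and hence $\rho y'=y'$.
\end{proof}

\section{The $q$-expansion of a Kummer class}\label{sec:q}
Fix a prime $p$ and a finite set $S$ of primes containing $p$. Put $D=\Q_p/\Z_p$, $\mu=\mu_{p^\infty}$, $\Z_S=\prod_{\ell\in S}\Z_\ell$ and $\Q_S=\prod_{\ell\in S}\Q_\ell$. Let $\Delta\subset\Q_{>0}^\times$ be the group generated by $S$. The letter $M$ denotes an integer $M\ge3$ in $\Delta$, and $n$ denotes a power of $p$. We write $\be(\tau)=e^{2\pi i\tau}$, $q^m=\be(m\tau)$, $[s,t]=\sm s00t$ and $\bK_\ell=\SL_2(\Z_\ell)$. Cohomology of topological groups is continuous.

For $\ell\ne p$, the abelianization of $\bK_\ell$ is an $\ell$-group, and its Sylow $p$-subgroups are cyclic or generalized quaternion. Hence
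\begin{equation}\label{eq:tame}
H^1(\bK_\ell,D)=H^2(\bK_\ell,D)=0\qquad(\ell\ne p).
\end{equation}
We will also use the standard fact that a vector in a smooth $\SL_2(\Q_\ell)$-module that is fixed by all upper unipotent matrices is fixed by $\SL_2(\Q_\ell)$.

\subsection{Kummer classes}
Let $\cF_M$ be the field of modular functions of level $M$ with Fourier coefficients in $\Q(\zeta_M)$. Let $\cF=\bigcup_M\cF_M$ and $k_S=\bigcup_M\Q(\zeta_M)$. The group $\GL_2(\Q_S)$ acts smoothly on $\cF$ on the right \cite[Chapter 6]{Shi}. An element $\gamma\in\GL_2^+(\Z[1/S])$ acts by $f\mapsto f\circ\gamma$, and $[1,t]$ with $t\in\Z_S^\times$ acts on Fourier coefficients by $\zeta\mapsto\zeta^t$.

Put
\[
\tH_S=\varinjlim_M\Hom(\Gamma(M),\mu)=\varinjlim_MH^1(Y(M)_{\Qb},\mu).
\]
By Kummer theory, this is the group of classes $f\otimes\frac1n\in(\Qb\cF)^\times\otimes D$ such that $f$ has a meromorphic $n$th root on the upper half-plane. The corresponding character is the one by which the root transforms. Since the cusp $\infty$ is rational, the $G_{k_S}$-invariant classes are those for which we can take $f\in\cF$. They form a smooth $\GL_2(\Q_S)$-submodule $H_S$ of $(\cF^\times/k_S^\times)\otimes D$. We usually omit the subscript $S$.

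\begin{lem}\label{lem:lower}
If $\ell\in S$ and $\ell\ne p$, then $H_S^{\bK_\ell}=H_{S-\{\ell\}}$.
\end{lem}
\begin{proof}
By \eqref{eq:tame} and inflation--restriction, $\tH_S^{\bK_\ell}=\tH_{S-\{\ell\}}$. Inertia at $\ell$ acts trivially on this group, by good reduction, and it maps onto $\Gal(k_S/k_{S-\{\ell\}})$.
\end{proof}

\subsection{Expansions}
Let $\cO=\bigcup_M\Z_{(p)}[\zeta_M]$, let $W_M=1+q^{1/M}\cO[[q^{1/M}]]$, and let $W=\bigcup_MW_M$. We write $W\otimes D=\varinjlim W/W^n$ multiplicatively. The group $W_M$ is complete and its graded pieces are torsion-free. So a nontrivial class in $W/W^n$ has a representative $1+cq^m+\cdots$ with $c\notin n\cO$, and its \emph{leading exponent} $m$ and \emph{leading coefficient} $c\bmod n$ are well defined. The translations $\tau\mapsto\tau+s$ with $s\in\Z[1/S]$ extend by continuity to an action on $W$ of the upper unipotent subgroup of $\GL_2(\Q_S)$.

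The regular functions on $Y(M)$ over $\Q(\zeta_M)$ have expansions in
\[
R=\Z[\zeta_M][[q^{1/M}]][q^{-1}]\otimes\Q.
\]
The ring $\Z[\zeta_M][[q^{1/M}]]$ is regular and has the same Picard group as $\Z[\zeta_M]$, so $\Pic(R)=0$. By Gauss's lemma, every unit of $R$ has the form $cq^vF$, with $c$ constant and $F\in1+q^{1/M}\Z[\zeta_M][[q^{1/M}]]$.

Let $\xi=f\otimes\frac1n\in H$ with $f\in\cF_M$. The divisor of $f$ on $Y(M)$ is divisible by $n$, so
\begin{equation}\label{eq:factor}
f=cq^vFh^n
\end{equation}
with $F$ as above and $h$ in the fraction field of $R$. We define $F_\xi=F\otimes\frac1n\in W\otimes D$. The map $\xi\mapsto F_\xi$ is a homomorphism. It commutes with Galois conjugation of coefficients and with the substitutions $\tau\mapsto m\tau+s$, for $m\in\Delta$ and $s\in\Z[1/S]$.

We use the theorem of Calegari, Dimitrov and Tang \cite[Theorem 1.0.1 and Remark 6.3.1]{CDT}: a modular function for a finite index subgroup of $\SL_2(\Z)$, holomorphic on the upper half-plane and meromorphic at the cusps, whose Fourier coefficients are integers of a number field, is modular for a congruence subgroup.

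\begin{prop}\label{prop:qexp}
The map $\xi\mapsto F_\xi$ is injective. Moreover, $H^{\SL_2(\Q_p)}=0$.
\end{prop}
\begin{proof}
Suppose that $F_\xi=1$. We may take $f$ holomorphic on the upper half-plane, so that $h\in R$ in \eqref{eq:factor}. The series $F^{1/n}$ is $p$-integral by assumption, and it is integral away from $p$ by the binomial theorem. So $(f/c)^{1/n}$ has bounded denominators, and $\xi$ is a congruence character of $\Gamma(M)$. By \eqref{eq:tame}, its level lies in $\Delta$. Thus $\xi=0$ in $\tH$.

If $\xi\ne0$ is fixed by $\SL_2(\Q_p)$, then the leading coefficient $c\in\Z_{(p)}[\zeta_M]$ of $F_\xi$ satisfies $(\zeta-1)c\in n\cO$ for all $\zeta\in\mu$. If $\zeta$ has large order, then $1$ and $\zeta$ are part of a basis of $\cO$ over $\Z_{(p)}[\zeta_M]$. So $c\in n\cO$, a contradiction.
\end{proof}

Every $F\in W_M$ is uniquely a product $\prod_m\mathrm{AH}(c_mq^m)$ with $c_m\in\cO$, where $\mathrm{AH}$ is the Artin--Hasse exponential at $p$. Let $F^\flat$ be the product of the factors with $m\in\Delta$. Then $\log F^\flat$ is the part of $\log F$ with exponents in $\Delta$. So $F\mapsto F^\flat$ is a projection of $W$ onto a subgroup $W^\flat$, and it commutes with translations.

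\begin{lem}\label{lem:multone}
Let $\xi\in H$. If $F^\flat_{\xi|z}=1$ for all scalar matrices $z\in\Z_S^\times$, then $\xi=0$.
\end{lem}
\begin{proof}
Suppose that $\xi\ne0$ has level $M$. Replace $\xi$ by one of the finitely many $\xi|z$, so that the leading exponent $m$ of $F_\xi$ is as small as possible. By assumption $m\notin\Delta$, so some prime $r\notin S$ divides $Mm$. The curve $Y(M)$ is the complement of an \'etale divisor in a smooth proper curve over $\Z[\zeta_M,1/M]$. So the Eichler--Shimura congruence relation at $r$ (see \cite{Del}) holds on $H^1(Y(M)_{\Qb},\mu)$. On expansions it reads
\[
\prod_{i\bmod r}F_\xi\Big(\frac{\tau+iM}r\Big)\cdot F_{\xi|[r^{-1},r]}(r\tau)=F_{\xi|[1,r]}(\tau)\,F_{\xi|[r^{-1},1]}(\tau)^r.
\]
The product over $i$ has leading exponent $m/r$, because $r$ is a $p$-adic unit. Since $[s,t]=s\,[1,t/s]$, the other three factors have leading exponent at least $m$. This is a contradiction.
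\end{proof}

\subsection{Binomials}
Let $\cS(\Q_S)$ be the group of locally constant compactly supported functions $\Q_S\to\Z$. By the identity $\prod_{\zeta^\ell=1}(1-\zeta X)=1-X^\ell$, there is a translation-equivariant homomorphism
\[
\pi:\cS(\Q_S)\to W,\qquad 1_{s+m^{-1}\Z_S}\mapsto1-\be(ms)q^m\qquad(s\in\Z[1/S],\ m\in\Delta).
\]
By a \emph{difference operator} we mean a product $\partial=\prod_{\ell\in S}(u_\ell-1)$, where each $u_\ell\in\SL_2(\Q_\ell)$ is upper unipotent.

\begin{lem}\label{lem:binom}
The map $\pi^\flat:\cS(\Q_S)\otimes D\to W^\flat\otimes D$ is injective. Its image contains $(W^\flat\otimes D)|\partial$ for every difference operator $\partial$.
\end{lem}
\begin{proof}
Fix $M$, and let $m$ run through $\Delta\cap\frac1M\Z$. Let $A_m$ be the $\Z_{(p)}$-span of the functions $1_{s+m'^{-1}\Z_S}$ with $m'\ge m$ in this set. Let $B_m$ be the group of series in $W_M^\flat$ congruent to $1$ modulo $q^m$. Then $\pi^\flat(A_m)\subseteq B_m$.

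The additive relations among the roots of unity in $\cO$ are generated by the vanishing of the sums over cosets of $\mu_\ell$, for $\ell\in S$. The corresponding sums of generators of $A_m$ lie in $A_{\ell m}$. So $\pi^\flat$ is an isomorphism on graded pieces, and $A_{1/M}/A_m\cong W_M^\flat/B_m$ for all $m$.

Fix $\partial$. Every sufficiently large $m'\in\Delta$ is so divisible by some $\ell\in S$ that $u_\ell$ fixes $1_{s+m'^{-1}\Z_S}$ and $\mathrm{AH}(cq^{m'})$. Hence $\partial$ kills $A_m$ and $B_m$ for large $m$. This proves the second assertion. It also shows that an element of the kernel is killed by every $\partial$. Such an element is zero, because its support is compact.
\end{proof}

\section{Kummer classes and Siegel units}\label{sec:siegel}

\subsection{The universal distribution}
Let $\cS_\ell$ be the group of locally constant compactly supported functions $\Q_\ell^2\to\Z$. We use row vectors and the action $(\Phi|\gamma)(v)=\Phi(v\gamma^{-1})$. Let $\cS_\ell^\circ$ be the subgroup of functions vanishing at $0$. Let $X_\ell$ be the set of primitive vectors in $\Z_\ell^2$, and let $\cC_\ell$ be the group of locally constant functions $X_\ell\to\Z$. For a $\Z_\ell^\times$-module $A$, let $\ind A=\bigoplus_{i\in\Z}A|\ell^i$ be the induced $\Q_\ell^\times$-module. Then
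\begin{equation}\label{eq:ind}
\cS_\ell^\circ=\ind\cC_\ell,\qquad\cS_\ell^{\bK_\ell}=\ind(\Z\cdot1_{\Z_\ell^2}),\qquad\cS_\ell/\cS_\ell^{\bK_\ell}=\ind(\cC_\ell/\Z).
\end{equation}
Call a $\Q_\ell^\times$-module \emph{good} if it is a finite successive extension of modules $\ind A$ with $A$ free over $\Z$. For a family $\Lambda=(\Lambda_\ell)_{\ell\in S}$ of good modules, form the coinvariants
\[
U(\Lambda)=\Big(\bigotimes_{\ell\in S}\Lambda_\ell\otimes D\Big)_\Delta.
\]
Let $U$ be this group for the family $(\cS_\ell)$. Let $\cE$ be the group obtained when $\cS_p$ is replaced by $\cS_p^\circ$. Since $\cS_p/\cS_p^\circ=\Z$, the group $\GL_2(\Q_p)$ acts trivially on the kernel of the natural map $\cE\to U$.

\begin{lem}\label{lem:exact}
The functor $U(\Lambda)$ preserves short exact sequences of good modules in each variable. If $\Lambda_\ell=\ind A$, then $U(\Lambda)$ is a direct sum of copies of $A\otimes D$, functorially in $A$.
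\end{lem}
\begin{proof}
Let $\Delta'$ be the group generated by a subset $S'$ of $S$. A module $\bigotimes_{\ell\in S'}\ind A_\ell$, with each $A_\ell$ free over $\Z$, is a direct sum of free abelian groups permuted simply transitively by $\Delta'$. Hence $\bigotimes_{\ell\in S'}\Lambda_\ell$ is free over $\Z[\Delta']$. The case $S'=S$ gives the first assertion. For the second, take coinvariants under $\ell$, and then use the case $S'=S-\{\ell\}$.
\end{proof}

\begin{lem}\label{lem:inv}\hfill
\begin{enumerate}
\item Let $\Lambda_\ell\in\{\cS_\ell,\cS_\ell^\circ\}$, and let $\Gamma=\prod\Gamma_\ell$ be an open subgroup of $\GL_2(\Z_S)$. Suppose that, for each $\ell$, the integer $e$ kills every homomorphism $\Gamma_\ell\to D$ that vanishes on all elements with a fixed point in $X_\ell$. Then $e\,U(\Lambda)^\Gamma\subseteq U\big((\Lambda_\ell^{\Gamma_\ell})_\ell\big)$.
\item For every $\ell\in S$, we have $U^{\SL_2(\Q_\ell)}=0$.
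\end{enumerate}
\end{lem}
\begin{proof}
(1) Suppose that $f\in\cC_\ell\otimes D$ is $\Gamma_\ell$-invariant modulo constants. Then $\gamma\mapsto f|\gamma-f$ is a homomorphism as in the statement, so $ef\in\cC_\ell^{\Gamma_\ell}\otimes D$. Let $\Phi\in U(\Lambda)^\Gamma$. By \eqref{eq:ind} and Lemma \ref{lem:exact}, the image of $e\Phi$ is zero when any one $\Lambda_\ell$ is replaced by the good module $\Lambda_\ell/\Lambda_\ell^{\Gamma_\ell}=\ind(\cC_\ell/\cC_\ell^{\Gamma_\ell})$. Exactness in each variable now lets us replace $\Lambda_\ell$ by $\Lambda_\ell^{\Gamma_\ell}$, one prime at a time.

(2) The group $\bK_\ell$ is generated by elements with a fixed point in $X_\ell$. So the same argument shows that $U^{\bK_\ell}$ is obtained by replacing $\cS_\ell$ by $\cS_\ell^{\bK_\ell}$. Consider the map $U^{\bK_\ell}\to U/U^{\bK_\ell}$ given by $[\ell,1]\in\GL_2(\Q_\ell)$. It is induced by the map $\Z\to\cC_\ell/\Z$ sending $1$ to $1_{\ell\Z_\ell\times\Z_\ell^\times}$, so it is injective by Lemma \ref{lem:exact}. But it kills $U^{\SL_2(\Q_\ell)}$, because this subgroup is stable under $\GL_2(\Q_\ell)$.
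\end{proof}

\subsection{Siegel units}
For $a\in\frac1M\Z^2-\Z^2$, let $g_a$ be the Siegel unit. We recall its properties from \cite[Chapter 2]{KL}. It is a congruence modular function, equal to a constant times a power of $q$ times
\[
\prod_{0<u\in a_1+\Z}(1-\be(a_2)q^u)\prod_{0<u\in-a_1+\Z}(1-\be(-a_2)q^u).
\]
The function $g_a^{12M}$ lies in $\cF_M$ and depends only on $a\bmod\Z^2$, and
\begin{equation}\label{eq:transf}
g_a^{12M}|\gamma=g_{a\gamma}^{12M}\qquad(\gamma\in\GL_2(\Z_S)).
\end{equation}
If $\gamma\in\SL_2(\Z)$ and $a\gamma\equiv a\pmod{\Z^2}$, the transformation law of the Klein forms gives
\begin{equation}\label{eq:klein}
g_a^2\circ\gamma=\theta(\gamma)\,\be(\det(a,a\gamma))\,g_a^2,
\end{equation}
where $\theta$ is the character of $\eta^4$. By \eqref{eq:tame}, a prime-to-$p$ power of $g_a$ lies in $\cF$ up to a constant. So $g_a\otimes t\in H$ is defined for $t\in D$.

Write $[a]=1_{a+\Z_S^2}$ and $\Phi^+=\Phi+\Phi|(-1)$. Let $U^0$ be the kernel of the map $U\to D$ given by evaluation at $0$. It is generated by the $[a]\otimes t$ with $a\notin\Z^2$, and it contains the image of $\cE$. The formula
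\[
P(\Phi)(\tau)=\prod_{0<u\in\Z[1/S]}\pi\big(\Phi(u,\cdot)\big)(u\tau)
\]
is invariant under $\Delta$, so it defines a map $P:U\to W\otimes D$. The expansion of $g_a\otimes t$ is $P([a]^+\otimes t)$. By Proposition \ref{prop:qexp}, there is therefore a homomorphism
\[
g:U^0\to H,\qquad[a]\otimes t\mapsto g_a\otimes t,\qquad F_{g\Phi}=P(\Phi^+).
\]
It commutes with $\GL_2(\Z_S)$ by \eqref{eq:transf}, and with the matrices $[m,m']$ for $m,m'\in\Delta$ by the formula for $P$. Hence it commutes with $\GL_2(\Q_S)$. Let $E\subseteq H$ be the image of $\cE$ under $g$.

\begin{lem}\label{lem:generic}\hfill
\begin{enumerate}
\item For every difference operator $\partial$, we have $H|\partial\subseteq E$.
\item For $\Phi\in U^0$, we have $g\Phi=0$ if and only if $\Phi^+=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Psi\in\bigotimes\cS_\ell\otimes D$ be supported in $\Z_S^\times\times\Q_S$. Then $g\Psi\in E$. Only the factor with $u=1$ contributes to $P(\Psi^+|z)^\flat$, so
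\[
F^\flat_{g\Psi|z}=\pi^\flat(\psi_z),\qquad\text{where }\psi_z(v)=\Psi^+(z^{-1},z^{-1}v).
\]
The family $(\psi_z)$ determines $\Psi^+$. Since $-1$ acts freely on $\Z_S^\times$, every even locally constant map $\Z_S^\times\to\cS(\Q_S)\otimes D$ arises in this way.

Let $\xi\in H|\partial$. By Lemma \ref{lem:binom}, we can choose $\Psi$ such that $F^\flat_{\xi|z}=F^\flat_{g\Psi|z}$ for all $z$. Then $\xi=g\Psi$ by Lemma \ref{lem:multone}. This proves (1).

If $\Phi^+=0$, then $F_{g\Phi}=1$, so $g\Phi=0$. Conversely, suppose that $g\Phi=0$. Applying $\partial$ to a function gives one supported in $\Q_S^\times\times\Q_S$, and $\Q_S^\times=\Delta\times\Z_S^\times$. So $\Phi|\partial$ is represented by some $\Psi$ as above, and $\Psi^+=0$ by Lemma \ref{lem:binom}. Thus $\Phi^+$ is killed by every $\partial$. Applying Lemma \ref{lem:inv}(2) at one prime after another, we get $\Phi^+=0$.
\end{proof}

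By part (2), there is an equivariant injection
\[
\iota:g(U^0)\to U^0,\qquad g\Phi\mapsto\Phi^+,
\]
and $g\circ\iota$ is multiplication by $2$. Put $\bG=\SL_2(\Q_p)$ and $\cE^+=\{\Phi^+:\Phi\in\cE\}$. The map $\iota$ identifies $E$ with the image of $\cE^+$ in $U$. So there is an exact sequence
\begin{equation}\label{eq:E}
0\to T\to\cE^+\to E\to0
\end{equation}
in which $\bG$ acts trivially on $T$.

\subsection{The action of $\SL_2(\Q_p)$}
\begin{prop}\label{prop:trivial}
The group $\bG$ acts trivially on $H/E$.
\end{prop}
\begin{proof}
Let $\ell\in S-\{p\}$. We first show that $H^1(\bK_\ell,\cE^+)=0$. The module $\cC_p$ is free over $\Z[\{\pm1\}]$. So $\cE^+$ is isomorphic to the $\{\pm1\}$-coinvariants of $\cE$, and the proof of Lemma \ref{lem:exact} applies with $\pm\Delta'$ in place of $\Delta'$. By \eqref{eq:ind}, the $\bK_\ell$-module $\cE^+$ is thus an extension of a sum of copies of $(\cC_\ell\otimes D)/D$ by a sum of copies of $D$. Shapiro's lemma gives $H^1(\bK_\ell,\cC_\ell\otimes D)=\Hom(\Z_\ell,D)=0$, and the vanishing follows from \eqref{eq:tame}. By \eqref{eq:E}, the group $H^1(\bK_\ell,E)$ embeds in $H^2(\bK_\ell,T)$, so $\bG$ acts trivially on it.

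We now use induction on $|S|$. Let $I$ be the augmentation ideal of $\Z[\bG]$; since $\bG$ is perfect, $I=I^2$. Let $Q$ be the quotient of $H/E$ by its $\bG$-invariants. Then $Q^{\bG}=0$.

Suppose that the image of $\xi\in H$ in $Q$ is fixed by $\bK_\ell$, where $\ell\ne p$. Then the image of $\xi I$ in $H/E$ is fixed by $\bK_\ell$. By the first paragraph and Lemma \ref{lem:lower}, we have $\xi I^2\subseteq H_{S-\{\ell\}}+E$. By induction $\xi I=\xi I^3\subseteq E$, so $\xi$ maps to zero in $Q$.

Thus $Q^{\SL_2(\Q_\ell)}=0$ for every $\ell\in S$. Every difference operator kills $Q$ by Lemma \ref{lem:generic}(1), so $Q=0$.
\end{proof}

\begin{lem}\label{lem:H1}
The map $H^1(\bG,\cE)\to H^1(\bG,U)$ is zero.
\end{lem}
\begin{proof}
Let $B\subset\bG$ be the upper triangular subgroup. Restriction to $\{0\}\times\Q_p^\times$ identifies $\cS_p^\circ$ with the smooth induction from $B$ of the group $\cS(\Q_p^\times)$ of locally constant compactly supported functions. So $\cE$ is induced from $A=U(\Lambda)$, where $\Lambda_p=\cS(\Q_p^\times)$ and $\Lambda_\ell=\cS_\ell$ otherwise. Hence $H^1(\bG,\cE)=H^1(B,A)$.

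Consider a cocycle $B\to A$. The unipotent subgroup acts trivially on $A$, so the cocycle restricts to a homomorphism $\Q_p\to A$. This homomorphism vanishes near $0$ and is equivariant for $[p^{-1},p]$, so it is zero. By Lemma \ref{lem:exact}, the $\Z_p^\times$-module $A$ is a sum of copies of the group of locally constant functions $\Z_p^\times\to D$. After subtracting a coboundary, we may therefore assume that the cocycle vanishes on the $[t^{-1},t]$ with $t\in\Z_p^\times$. It is then determined by its value at $[p^{-1},p]$. This value is $\Z_p^\times$-invariant, so it equals $1_{\Z_p^\times}\otimes\Psi$ for some $\Psi\in\bigotimes_{\ell\ne p}\cS_\ell\otimes D$.

The cocycle $\gamma\mapsto(1_{\Z_p^2}-1_{\Z_p^2}|\gamma)\otimes\Psi$ of $\bG$ in $\cE$ restricts to the given one, and it is a coboundary in $U$.
\end{proof}

We need two facts about central extensions. By Moore \cite{Moo}, the universal topological central extension of $\bG$ has kernel the group of roots of unity of $\Q_p$. So $H^2(\bG,T)$ is killed by $2$ for every countable discrete $p$-primary group $T$ with trivial action. By Beyl \cite{Bey}, the Schur multiplier of $\SL_2(\Z/M\Z)$ has order at most $2$. So $H^2(\SL_2(\Z_S),\mu)$ is killed by $2$.

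\begin{thm}\label{thm:siegel}
We have $8H\subseteq g(U^0)$.
\end{thm}
\begin{proof}
Let $\xi\in H$. By Proposition \ref{prop:trivial}, the cocycle $\gamma\mapsto\xi|(\gamma-1)$ of $\bG$ takes values in $E$. By \eqref{eq:E} and Moore's theorem, twice this cocycle lifts to a cocycle with values in $\cE^+$. Lemma \ref{lem:H1} then gives $\Phi\in U$ such that $\Phi|(\gamma-1)=\iota(2\xi|(\gamma-1))$ for all $\gamma\in\bG$.

Write $\Phi=\Phi_0+[0]\otimes t$ with $\Phi_0\in U^0$, and put $\xi_1=4\xi-g\Phi_0$. Then
\[
\xi_1|(\gamma-1)=g\big([0]|(\gamma-1)\otimes t\big)\qquad(\gamma\in\bG).
\]
In particular $\xi_1$ is fixed by $\bK_p$. For $\kappa\in\bK_\ell$ with $\ell\ne p$, the formula shows that $\xi_1|(\kappa-1)$ is fixed by $\bG$, so it is zero by Proposition \ref{prop:qexp}. Thus $\xi_1\in\tH^{\SL_2(\Z_S)}$.

Every character $\SL_2(\Z)\to\mu$ is a congruence character of $p$-power level. So inflation--restriction embeds $\tH^{\SL_2(\Z_S)}$ in $H^2(\SL_2(\Z_S),\mu)$. Hence $2\xi_1=0$ and $8\xi=g(2\Phi_0)$.
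\end{proof}

\section{Descent to $X_0(N)$}\label{sec:descent}
In this section we prove Theorem \ref{thm:abelian}. Let $K$, $e$ and $x$ be as in its statement. Choose $S$ to contain the primes that divide $Np$ or ramify in $K$.

We regard $H^1(Y_0(N)_{\Qb},\mu)$ as the group of characters $\Gamma_0(N)\to\mu$ that are trivial on elements of finite order, and we write it additively. It contains $J[p^\infty]$: the class of a divisor $Z$ with $nZ=\mathrm{div}(f)$ corresponds to $f\otimes\frac1n$. It also contains the group $\cU=\cO(Y_0(N)_{\Qb})^\times\otimes D$ of \emph{unit classes}. If $f$ is a unit times an $n$th power, then $Z$ is equivalent to a cuspidal divisor. So
\[
J[p^\infty]\cap\cU\subseteq C.
\]
We write $\bar\xi$ for the image in $\tH$ of a character $\xi$. It is zero exactly when $\xi$ is a congruence character.

\subsection{Reduction to congruence characters}
Let $\Gamma_\ell$ be the group of matrices in $\GL_2(\Z_\ell)$ that are upper triangular modulo $N$ and whose determinant is an $e$th power, and let $\Gamma=\prod_{\ell\in S}\Gamma_\ell$. The field $\cF^\Gamma$ is the function field of $X_0(N)$ over an extension of $K$. So $x$ is represented by a function in $\cF^\Gamma$, and $\bar x\in H^\Gamma$. By Theorem \ref{thm:siegel} we can define
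\[
\Phi=\iota(8\bar x)\in(U^0)^\Gamma,\qquad\text{so that}\quad g\Phi=16\bar x.
\]

The group $\Gamma_\ell$ is generated by its diagonal, upper unipotent and lower unipotent elements. The unipotent ones have fixed points in $X_\ell$, and so do both factors of $[s,t]^e=[s^e,1][1,t^e]$. Hence Lemma \ref{lem:inv}(1) applies. It shows that $e\Phi$ is a sum of terms $\Phi_i\otimes t_i$, where each $\Phi_i$ is a $\Gamma$-invariant integral combination of the $[a]$. Since $\Phi\in U^0$, we may omit $[0]$ from these combinations. By \eqref{eq:transf}, each $g(\Phi_i\otimes t_i)$ is then the image of a unit class represented by a unit in $\cF^\Gamma$. Therefore
\begin{equation}\label{eq:s}
16e\,x\equiv s\pmod{\cU}
\end{equation}
for some congruence character $s$.

We view $s$ as a character of $\Gamma^1=\prod\Gamma_\ell^1$, where $\Gamma_\ell^1=\Gamma_\ell\cap\bK_\ell$. An element $\sigma\in G_\Q$ acts on such characters by conjugating the argument by $[1,\epsilon(\sigma)]$ and multiplying by $\epsilon(\sigma)$. Choose $j\in G_\Q$ such that $\epsilon(j)$ is $-1$ at $p$ and $1$ at all other primes. It acts on $H$ as the matrix $[1,-1]\in\GL_2(\Z_p)$. Put $x^\pm=x\pm jx$ and $s^\pm=s\pm js$. Then
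\[
2x=x^++x^-,\qquad16e\,x^\pm\equiv s^\pm\pmod\cU.
\]

\begin{lem}\label{lem:plus}
We have $2^7e\,x^+\in C$. If $\mu_p\not\subset K$, then also $ex^-\in C$.
\end{lem}
\begin{proof}
The character $s^+$ is trivial on diagonal matrices and on $\Gamma_\ell^1$ for $\ell\ne p$. So it is determined by its values on $\sm1101$ and $\sm10N1$. Conjugation by diagonal matrices shows that it is killed by $t^2-1$ for all $t\in\Z_p^\times$, and hence by $24$. This proves the first assertion unless $p=3$.

Let $p=3$. For $m\mid N$, let $\chi_m$ be the character of $\eta(m\tau)^8$ on $\Gamma_0(N)$. It is trivial on the same subgroups as $s^+$, and its values on the two matrices are $\zeta_3^m$ and $\zeta_3^{-N/m}$. So $s^+$ lies in the span of $\chi_1$ and $\chi_N$. (If $3\nmid N$, this is because $\SL_2(\Z_3)$ has abelianization $\Z/3\Z$.) Each $\chi_m-\chi_1$ is a unit class, so $s^+\equiv i\chi_1\pmod\cU$ for some $i$.

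If $9\mid N$, then $\chi_3=0$. If a prime $\ell\equiv-1\pmod3$ divides $N$, then $\chi_\ell=-\chi_1$. In both cases $\chi_1\in\cU$. In the remaining case, $\Gamma_0(N)$ has an element of order $3$. The character $\chi_1$ is nontrivial on it, while $s^+$ and the unit classes are trivial, so $3\mid i$. Thus $s^+\in\cU$ in all cases.

The character $s^-$ is trivial on upper and lower unipotent matrices, so $G_\Q$ acts on it by $\epsilon$. Its class modulo $\cU$ is fixed by $G_K$. If $\mu_p\not\subset K$, then $p$ is odd and $\epsilon(\sigma)-1$ is a $p$-adic unit for some $\sigma\in G_K$. Hence $s^-\in\cU$.
\end{proof}

\subsection{The minus part}
When $\mu_p\subset K$, the last argument loses a factor equal to the number of $p$-power roots of unity in $K$. The next proposition avoids this loss.

\begin{prop}\label{prop:minus}
We have $2^7pe\,x^-\in C$.
\end{prop}
\begin{proof}
The operator $1-[1,-1]$ maps $\cS_p$ to $\cS_p^\circ$, so it induces a map $U\to\cE$. Let $\Psi\in\cE$ be the image of $\Phi$; then $g\Psi=16\bar x^-$. The element $\Psi$ is fixed by $\Gamma_\ell$ for $\ell\ne p$ and by the diagonal matrices in $\Gamma_p$. As a $\GL_2(\Z_p)$-module, $\cE$ is a sum of copies of $\cC_p\otimes D$. For $\gamma\in\Gamma_p$, the element $\Psi|(\gamma-1)$ lies in the kernel of $\cE\to U$, so its components are constant functions. They vanish if $\gamma$ has a fixed point in $X_p$. Therefore $\Psi\in\cE^\Gamma$.

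The subgroup in Lemma \ref{lem:inv}(1) is divisible. So $\Psi=\Psi_0+\Psi_1$, where $\Psi_1\in\cE^\Gamma$ is killed by $e$, and $g\Psi_0=\bar u$ for a unit class $u$ represented in $\cF^\Gamma$. Put $\xi=16x^--u$, so that $\bar\xi=g\Psi_1$. Let $n$ be the $p$-part of $4pe$. It is enough to show that $2n\xi\in\cU$.

Let $z$ be the scalar matrix $(1+2p)^e\in\Gamma_p$, and extend it to an automorphism of $\Qb\cF$. It commutes with $\SL_2(\Z_S)$, so it acts on Kummer classes at each level, and it fixes $\xi$. It multiplies congruence characters by $z^2$, and $z^2-1\in n\Z_p^\times$. Hence
\begin{equation}\label{eq:z}
\text{a congruence character fixed by $z$ is killed by $n$.}
\end{equation}

\emph{Step 1: the character $n\xi$ factors through $\Gamma_p^1$.} Put $\Gamma'=\prod_{\ell\ne p}\Gamma_\ell^1$ and $A=\varinjlim_i\Hom(\Gamma_0(N)\cap\Gamma(p^i),\mu)$. The inflation--restriction sequence
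\[
0\to\Hom(\Gamma',\mu)\to A\to\tH^{\Gamma'}\to H^2(\Gamma',\mu)
\]
is equivariant for $\bK_p$, which acts trivially on the outer terms. Let $I$ be the augmentation ideal of $\Z[\bK_p]$. Let $B$ be the group of elements of $\cE[n]$ fixed by $\Gamma'$ and $z$; it contains $\Psi_1$.

We claim that $B=BI$. The group $B$ is stable under multiplication by locally constant functions on $\mathbb P^1(\Q_p)$. So it is generated by elements $\Theta$ that are supported in a disc $t+p^i\Z_p$ of one of the two standard charts, and fixed by the unipotent $\kappa\in\bK_p$ that translates this chart by $p^i$. Let $\Theta'$ be the restriction of $\Theta$ to $t+np^i\Z_p$. Then $\Theta=\sum_{h=0}^{n-1}\Theta'|\kappa^h\equiv n\Theta'=0\pmod{BI}$, which proves the claim.

By the exact sequence, the elements of $g(BI)$ lift to $A$. If $\alpha$ is such a lift, then $\alpha|(z-1)$ and $n\alpha$ lie in $\Hom(\Gamma',\mu)$. So the elements of $\alpha I$ are fixed by $z$ and killed by $n$. Since $B=BI^2$, the class $\bar\xi$ has a lift to $A$ with these two properties. It differs from the image of $\xi$ by a congruence character fixed by $z$. By \eqref{eq:z}, $n\xi$ is zero in $A$, as required.

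\emph{Step 2: the character $2n\xi$ is a unit class.} We use again that $\cE$ is a sum of copies of $\cC_p\otimes D$. It lets us write $\Psi_1=\sum n_a[a]\otimes\frac1n$, where the integral combination $\sum n_a[a]$ is $\Gamma_p$-invariant and no $a$ lies in $\Z_p^2$. Choose a multiple $M$ of $N$ that clears the denominators of all the $a$, and let $M'$ be its prime-to-$p$ part. Put $v=\prod g_a^{n_a}$ and $\Gamma''=\Gamma_0(N)\cap\Gamma(M'^2)$.

The unit $v^{12M}$ is fixed by $\Gamma''$ and by $z$. The character $v^{12M}\otimes\frac1{12Mn}$ of $\Gamma''$ has image $\bar\xi$ in $\tH$. By \eqref{eq:z}, the restriction of $n\xi$ to $\Gamma''$ is therefore the $p$-primary part of the character by which $v$ transforms.

Write $a=a'+a''$ with $a'\in\Z[1/p]^2$ and $a''\in\frac1{M'}\Z^2$, and put $v'=\prod g_{a'}^{n_a}$. The classes of $a$ and $a'$ modulo $\Z^2$ have the same stabilizer in $\Gamma''$. For $\gamma$ in this stabilizer,
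\[
\det(a,a\gamma)-\det(a',a'\gamma)=\det(a'\gamma^{-1}-a'\gamma,\,a'')+\det(a'',\,a''\gamma-a'')
\]
is an integer, because $a'\gamma^{-1}-a'\gamma$ and $a''\gamma-a''$ lie in $M'\Z^2$. By \eqref{eq:klein}, the stabilizer fixes $(g_a/g_{a'})^2$. Taking products over orbits, we see that $\Gamma''$ fixes $(v/v')^2$.

A power of $v'$ is a unit on $Y_0(N_p)$, where $N_p$ is the $p$-part of $N$. So the $p$-primary part $\chi$ of the character of $v'^2$ on $\Gamma_0(N)$ is a unit class, and it factors through $\Gamma_p^1$ by \eqref{eq:tame}. The characters $2n\xi$ and $\chi$ agree on $\Gamma''$, which is dense in $\Gamma_p^1$. By Step 1, they are equal.
\end{proof}

Since $2x=x^++x^-$, Lemma \ref{lem:plus} and Proposition \ref{prop:minus} prove Theorem \ref{thm:abelian}. This completes the proofs of Theorems \ref{thm:total} and \ref{thm:primary}.

\section{Complement: points that attain the bounds}\label{sec:sharp}
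We use the following facts. For a prime $\ell\ge5$, let $m$ be the numerator of $(\ell-1)/12$. The class $c$ of $(\infty)-(0)$ in $J_0(\ell)$ has order $m$, and the Shimura subgroup $\Sigma_\ell=\ker(J_0(\ell)\to J_1(\ell))$ is isomorphic to $\mu_m$ \cite[II.11]{Maz}. For a prime $r\ne\ell$, the map $J_0(\ell)^2\to J_0(\ell r)$ given by the two degeneracy maps has kernel $\{(y,-y):y\in\Sigma_\ell\}$ \cite[Theorem 4.3]{Rib84}. Finally, when $N$ is square-free all the cusps are rational, so the order of $\sigma x-x$ divides $\ordC(x)$ for every $\sigma\in G_\Q$.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For (1), take a prime $N\equiv1\pmod{12p^a}$ and a point $x\in\Sigma_N$ of order $p^a$. It generates $\Q(\zeta_{p^a})$, and complex conjugation sends it to $-x$.

The construction for (2) is modelled on Kolyvagin's derivative classes. Let $\ell\equiv11\pmod{12}$ be prime, so that $m=(\ell-1)/2$ is odd. The cover $f:X_1(\ell)\to X_0(\ell)$ is \'etale and cyclic of degree $m$. We use the model of $X_1(\ell)$ in which the cusps above $\infty$ are rational; the others are defined over $\Q(\zeta_\ell)$. Let $\sigma\in G_\Q$ restrict to a generator of $\Gal(\Q(\zeta_\ell)/\Q)$.

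Let $Z_1$ be the divisor of the unit $g_{(0,1/\ell)}^{12\ell}$ on $X_1(\ell)$. It has coefficient $\ell$ at each cusp above $\infty$. By \eqref{eq:transf}, we have $\sigma Z_1=\delta Z_1$ for a generator $\delta$ of the covering group. Let $Z_2$ be the image of $Z_1$ under the Fricke involution. It has coefficient $\ell$ at each cusp above $0$, so $\sigma Z_2=Z_2$. Since $f_*(Z_1+Z_2)=0$, there is a cuspidal divisor $Z$ with
\[
(\delta-1)Z=Z_1+Z_2.
\]
The class of $Z$ is fixed by $\delta$. As $f$ is cyclic and \'etale, this class is a pullback from $X_0(\ell)_{\Qb}$. After subtracting a multiple of $f^*(\infty)$ from $Z$, we can write it as $f^*y$ for a torsion point $y$ of $J_0(\ell)$. The image of $y$ in $J_0(\ell)/\Sigma_\ell$ is defined over $\Q(\zeta_\ell)$.

The cuspidal divisor $(\sigma-1)Z-Z_1$ is fixed by $\delta$, has degree zero, and has coefficient $-\ell$ above $\infty$. So it equals $-\ell f^*((\infty)-(0))$, and
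\[
\sigma y-y\equiv-\ell c\pmod{\Sigma_\ell}.
\]
This element has order $m$ modulo $\Sigma_\ell$, since $\Sigma_\ell$ has no nonzero rational point.

Now choose a prime $r\equiv1\pmod\ell$ and put $N=\ell r$. Let $x_1\in J_0(N)$ be the image of $(y,-y)$. Let $x_2\in J_0(N)$ be the image, under one degeneracy map, of a point of order $\ell$ in $\Sigma_r$. Then $x=x_1+x_2$ generates $\Q(\zeta_\ell)$, so it has degree $d=\ell-1$. The point $\sigma x-x$ has order $m\ell=d(d+1)/2$, and this number divides $\ordC(x)$.
\end{proof}

\end{document}
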